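\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\def \N {\mathbb N}
\def \Z {\mathbb Z}
\def \R {\mathbb R}
\def \F {\mathcal{F}}
\def \O {\mathcal{O}}
\def \PP {\mathcal{P}}
\def \TT {\mathcal{T}}
\def \RP {{\bf RP}}
\def \ep {\epsilon}

\begin{document}

\title[Nil-Bohr sets, complexity and Birkhoff recurrence]{Nil-Bohr sets,
systems of polynomial complexity and Birkhoff recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Huang, Shao and Ye proved that a set of $d$-topological recurrence meets
every Nil$_d$ Bohr$_0$-set, and asked about the converse. We show that the
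converse fails even when the hypothesis is imposed for all steps at once and
the conclusion is weakened to single recurrence: there is a syndetic set of
integers whose difference set contains no Nil-Bohr$_0$ set of any step.

This is a special case of a theorem in which nilpotent groups play no role.
Given countably many uniformly recurrent families of systems of polynomial
complexity, we construct a set $S\subset\N$ along which every point of every
one of these systems recurs, although $S$ is not a set of recurrence for a
certain minimal, boundedly finite-to-one extension of an odometer. So no such
collection of systems can account for all obstructions to Birkhoff
recurrence.
\end{abstract}

\maketitle

\section{Introduction}

The usual way to show that a set of integers is not a set of recurrence is to
find a rotation, or more generally a nilrotation, in which some point does
not return along that set. The theory of Nil-Bohr sets and higher order
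almost automorphy developed by Huang, Shao and Ye \cite{HSY11,HSY16} suggests
that such obstructions might be the only ones. In this paper we prove that
they do not suffice even for single recurrence, and that the list cannot be
completed by adding countably many further uniformly recurrent families of
polynomial complexity. We first describe the background and then state the
results.

\subsection{Background}

\subsubsection{Birkhoff recurrence sets and Bohr$_0$-sets}

For a topological dynamical system (t.d.s.) $(X,T)$, a point $x$ and an open
set $U$, write
$$N(x,U)=\{n\in\Z: T^nx\in U\},\qquad
N(U,U)=\{n\in\Z:U\cap T^{-n}U\ne\emptyset\}.$$
A set $S\subset\Z$ is a {\em Birkhoff recurrence set} if it meets $N(U,U)$
for every minimal system and every nonempty open $U$. These sets form the
family $\F_{Bir}$. Equivalently, $S$ meets $A-A$ for every syndetic set $A$.

F{\o}lner \cite{Fo} showed that $A-A$ contains a Bohr$_0$-set apart from a set
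of density zero; see also Veech \cite{V68}. Whether the exceptional set is
needed for syndetic $A$ is known as Katznelson's question \cite{Ka}. Its
history is told in \cite{GKR}, and it is listed as open in \cite{Gre,LWYZ}.
For sets of positive density the exceptional set is needed, by the example
of K\v{r}\'{\i}\v{z} \cite{Kr}; see also \cite{Gr1}. Positive answers are
known for nilsystems and their proximal extensions \cite{HKM}, for certain
skew products \cite{GKR}, and for subsets of the difference set of an
$I_0$-set \cite{Gr2}.

\subsubsection{Nil$_d$ Bohr$_0$-sets and higher order almost automorphy}

Following Host and Kra \cite{HK}, a {\em Nil$_d$ Bohr$_0$-set} is a set
containing $N(x,U)$, where $x$ is a point of a $d$-step nilsystem and $U$ is
a neighborhood of $x$. These sets form a filter $\F_{d,0}$. Put
$\F_{\infty,0}=\bigcup_d\F_{d,0}$, and let $\F_{d,0}^*$ consist of the sets
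which meet every member of $\F_{d,0}$. Let $\F_{Bir_d}$ be the family of sets
of $d$-topological recurrence, defined like $\F_{Bir}=\F_{Bir_1}$ but with
$U\cap T^{-n}U\cap\dots\cap T^{-dn}U$ in place of $U\cap T^{-n}U$.

Huang, Shao and Ye proved that $\F_{Bir_d}\subset\F_{d,0}^*$. They also proved
that the return sets of a minimal system do not separate these families
\cite[Theorem 5.12]{HSY11}: a pair $(x,y)$ is regionally proximal of order
$d$ exactly when $N(x,U)\in\F$ for all neighborhoods $U$ of $y$, where $\F$
may be $\F_{d,0}^*$ or any of
\begin{equation}\label{six}
\F_{Poi_d},\quad \F_{Bir_d},\quad \F_{SG_d},\quad \F_{fSG_d},\quad
\F_{B_d},\quad \F_{P_d}.
\end{equation}
The other families here come from measurable recurrence, sums with gaps and
recurrence along cubes; we refer to \cite{HSY11} for their definitions. As a
consequence, a point $x$ of a minimal system is $d$-step almost automorphic
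if and only if $N(x,V)\in\F_{d,0}$ for each neighborhood $V$ of $x$
\cite[Theorem 6.8]{HSY11}.

\subsubsection{The converse problem}

It was left open in \cite{HSY11,HSY16} whether $\F_{Bir_d}=\F_{d,0}^*$. For
$d=1$ this is Katznelson's question. Alweiss \cite{Al} constructed a set in
$\F_{\infty,0}^*$ which is not in $\F_{Bir_2}$, and so settled the cases
$d\ge2$; see \cite{AF} for further consequences. His obstruction uses
three-term progressions. Indeed his example, in the form given by Green, is a
Birkhoff recurrence set \cite[Appendix A]{Gre}.

This leaves the weakest converse of all: is
$\F_{\infty,0}^*\subset\F_{Bir}$? In other words, does the difference set of a
syndetic set contain a Nil$_d$ Bohr$_0$-set for {\em some} $d$? If not, can
the nilsystems be supplemented by other systems of low complexity so as to
get a true statement? Neither question is decided by a counterexample to
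Katznelson's question, since a set can meet every Bohr$_0$-set and miss a
Nil$_2$ Bohr$_0$-set.

\subsection{Main results}

\subsubsection{Difference sets and Nil$_d$ Bohr$_0$-sets}

\begin{thm}\label{main-nil}
There is a set $S\subset\N$ which belongs to $\F_{d,0}^*$ for every $d\in\N$
and is not a Birkhoff recurrence set. Moreover, there is a syndetic set
$A\subset\Z$ such that $A-A$ is not a Nil$_d$ Bohr$_0$-set for any $d\in\N$.
\end{thm}

Taking only $d=1$ gives a negative answer to Katznelson's question, and
taking all $d$ strengthens the theorem of Alweiss from double to single
recurrence. No change of the order repairs the converse problem:

\begin{cor}\label{cor-families}
For all $d,e\in\N\cup\{\infty\}$, the family $\F_{e,0}^*$ is contained in none
of the six families \eqref{six}.
\end{cor}

\subsubsection{Families of polynomial complexity}

Only two properties of nilsystems enter the proof. By a {\em family of
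systems} we mean a pair $(X,\TT)$, where $(X,\rho)$ is a compact metric space
and $\TT$ is a nonempty set of homeomorphisms of $X$. We write
$[N]=\{1,\dots,N\}$.

\begin{de}\label{admissible}
A family of systems $(X,\TT)$ is {\em admissible} if it has the following
properties.
\begin{enumerate}
\item[(A1)] {\em Polynomial complexity.} For each $\ep>0$ there is $C>0$ such
that for every $N\ge2$ the set $\TT\times X$ can be split into at most $N^C$
classes, with
$$\rho(T_1^nx_1,T_2^nx_2)<\ep\qquad(0\le n\le N)$$
whenever $(T_1,x_1)$ and $(T_2,x_2)$ are in the same class.

\item[(A2)] {\em Uniform recurrence.} For each $\ep>0$ and $L\in\N$ there are
$\eta>0$ and $N_0$ such that
$$|\{n\in[N]:\rho(T^{Ln}x,x)<\ep\}|\ge\eta N$$
for all $N\ge N_0$, $T\in\TT$ and $x\in X$.
\end{enumerate}
\end{de}

The translations of a nilmanifold form an admissible family, and countably
many such families account for all nilsystems. A single minimal system of
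polynomial complexity is also admissible. See Section \ref{sec-adm}.

\begin{thm}\label{main}
Let $(X_k,\TT_k)$, $k\in\N$, be admissible families. Then there are a set
$S\subset\N$ and a minimal t.d.s. $(Y,T_Y)$ with the following properties.
\begin{enumerate}
\item For all $k\in\N$, $T\in\TT_k$, $x\in X_k$ and $\ep>0$ there is $n\in S$
with $\rho(T^nx,x)<\ep$.

\item $Y$ has a partition into at most $6^9$ clopen sets $U$, each of which
satisfies $N(U,U)\cap S=\emptyset$.

\item There is a factor map from $Y$ onto an odometer, all of whose fibers
have at most $6^{18}$ points.
\end{enumerate}
\end{thm}

The constants do not depend on the families, and we have not tried to reduce
them. For example, one set $S$ can be made to work for all nilsystems and all
primitive substitution subshifts together, since the latter are minimal, have
linear complexity, and are countable in number.

Property (3) shows how close the obstruction is to an almost automorphic
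system. The classical almost automorphic systems are the almost one-to-one
extensions of rotations, and the corollary below says that ``almost
one-to-one'' and ``finite-to-one'' behave in opposite ways.

\begin{cor}\label{cor-AA}
There is $S\subset\N$ such that:
\begin{enumerate}
\item if $x$ is a $d$-step almost automorphic point of a minimal system
$(X,T)$, where $d\in\N\cup\{\infty\}$, then for every $\ell\in\N$ and every
neighborhood $V$ of $x$ there is $n\in S$ with
$T^nx,T^{2n}x,\dots,T^{\ell n}x\in V$;

\item some minimal, boundedly finite-to-one extension of an odometer has a
nonempty open set $U$ with $N(U,U)\cap S=\emptyset$.
\end{enumerate}
\end{cor}

\subsubsection{The method}

By (A1) and (A2), recurrence at a given precision amounts to meeting each of
polynomially many dense subsets of $[N]$. We find two kinds of sets which do
this. A set $\{w_1,\dots,w_m\}$ of the first kind has the property that every
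small proportion of it is $3$-colorable. A set $A$ of the second kind is
$2$-colorable outside a small exceptional set of vertices, which can be moved
around. Neither kind is colorable with a bounded number of colors in general.
We attach a set $A_c$ of the second kind to each $w_c$, each on its own scale,
and form the sums of $w_c$ with the elements of $A_c$. These sums are still
times of recurrence, because a point may first return at the one time and then
at the other. They can be colored as follows. At each vertex we arrange that
few of the indices $c$ are in the exceptional position. The other indices are
handled by the $2$-colorings, and the few exceptional ones by a $3$-coloring
of the corresponding $w_c$.

Several ingredients have a known ancestry. The sets of the second kind and
their colorings are versions of the Hamming balls and niveau sets of
K\v{r}\'{\i}\v{z} \cite{Kr} and Ruzsa \cite{Ru}, also used in \cite{Gr1}. The
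sets of the first kind are arithmetic analogues of Erd\H{o}s' graphs of large
chromatic number whose small subgraphs are $3$-colorable \cite{Er}; random
sets of logarithmic size appear in this context in \cite{Ka}. Lemma
\ref{few-bad} is an elementary form of the large sieve. Shifted grids are a
standard covering device, and $Y$ is modeled on Keane's generalized Morse
sequences \cite{Ke}. The main new steps are the coloring in Proposition
\ref{link}, and the observation that both kinds of sets exist for arbitrary
lists of polynomially many dense sets.

\subsection{Organization of the paper}

Section \ref{sec-pre} collects notation, the facts on nilmanifolds that we
quote, and two estimates on residues. Section \ref{sec-adm} deals with
admissible families. In Section \ref{sec-trans} we construct the two kinds of
sets, and in Section \ref{sec-link} we color their combination. The main
results are proved in Section \ref{sec-proof}, which ends with two questions.

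\section{Preliminaries}\label{sec-pre}

\subsection{Colorings and odometers}

A t.d.s. is a compact metric space with a homeomorphism. A map $h$ defined on
$\Z$ is {\em proper for} $W\subset\N$ if $h(n+w)\ne h(n)$ for all $n\in\Z$ and
$w\in W$. We write $\Z_q=\Z/q\Z$, and $\|t\|$ for the distance from $t$ to the
nearest integer.

Given integers $b_j\ge2$ $(j\ge0)$, let $L_0=1$ and $L_{j+1}=b_jL_j$. The
compact group $\Omega=\varprojlim\Z/L_j\Z$ with the map
$\omega\mapsto\omega+1$ is an {\em odometer}. It is a minimal rotation. Each
$\omega\in\Omega$ has a unique expansion $\omega=\sum_{j\ge0}\omega_jL_j$ with
{\em digits} $0\le\omega_j<b_j$. Addition is done digit by digit, with carries
in $\{0,1\}$.

\subsection{Nilmanifolds}

A $d$-step nilsystem is a translation on $G/\Gamma$, where $G$ is a $d$-step
nilpotent Lie group and $\Gamma$ is a discrete cocompact subgroup. We use the
following standard facts.

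\begin{enumerate}
\item[(N1)] The orbit closure of a point in a nilsystem is isomorphic to a
subsystem of a nilsystem whose group is connected and simply connected. (Pass
to the open subgroup generated by the identity component and the translating
element, and apply \cite[1.11]{Le}.)
\end{enumerate}

In the remaining facts $G$ is connected, simply connected and $s$-step
nilpotent. We put $G_0=G_1=G$ and $G_{i+1}=[G_i,G]$ for $i\ge1$.

\begin{enumerate}
\item[(N2)] (Mal'cev; see \cite[Chapter II]{Ra}.) The exponential map of $G$
is a diffeomorphism, and multiplication is polynomial in exponential
coordinates. The group $\Gamma\cap G_i$ is cocompact in $G_i$. The group
$\Gamma$ is finitely generated and determines the pair $(G,\Gamma)$ up to
isomorphism. Finitely generated nilpotent groups are finitely presented, so
there are only countably many such pairs.

\item[(N3)] (Lazard, Leibman; see \cite[Appendix B]{GTZ}.) The sequences
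\begin{equation}\label{taylor}
g_u(n)=u_0\,u_1^{\binom n1}u_2^{\binom n2}\cdots u_s^{\binom ns},\qquad
u=(u_0,\dots,u_s)\in G_0\times\dots\times G_s,
\end{equation}
form a group under pointwise multiplication.

\item[(N4)] (Leibman \cite[Theorem B]{Le}.) For each $u$ there are $q\in\N$
and a closed sub-nilmanifold $Z\subset G/\Gamma$ such that the sequence
$(g_u(qn)\Gamma)_{n\in\Z}$ lies in $Z$ and is well distributed in $Z$. In
particular, every neighborhood of $g_u(0)\Gamma$ contains $g_u(n)\Gamma$ for
some $n\ge1$.
\end{enumerate}

\subsection{Residues modulo large primes}\label{sec-primes}

Let $\mu$ be the uniform probability measure on $[N]$, and let $\PP_N$ be the
set of primes in $[N^{1/4},2N^{1/4}]$. By the prime number theorem,
$|\PP_N|\ge N^{1/5}$ for large $N$. Fix a closed arc $J\subset\R/\Z$ of length
$\tau\in(0,1)$, and put
$$E_p=\{n\in[N]: n/p \bmod 1\in J\}.$$

\begin{lem}\label{pairwise}
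For distinct $p,q\in\PP_N$ we have, with absolute implied constants,
$$\mu(E_p)=\tau+O(N^{-1/4}),\qquad
\mu(E_p\cap E_q)=\mu(E_p)\mu(E_q)+O(N^{-1/2}).$$
\end{lem}

\begin{proof}
A union of residue classes modulo $M$ of density $\pi$ in $\Z$ has
$\mu$-measure $\pi+O(M/N)$. The classes modulo $p$ which define $E_p$ have
density $\pi_p=\tau+O(1/p)$. By the Chinese remainder theorem, the classes
modulo $pq\le4N^{1/2}$ which define $E_p\cap E_q$ have density $\pi_p\pi_q$.
\end{proof}

\begin{lem}\label{few-bad}
Let $\gamma>0$, and let $N$ be large in terms of $\gamma$ and $\tau$. If
$D\subset[N]$ and $\mu(D)\ge\gamma$, then at most $32/(\gamma\tau)^2$ primes
$p\in\PP_N$ satisfy $\mu(D\cap E_p)<\gamma\tau/2$.
\end{lem}

\begin{proof}
Put $f_p=1_{E_p}-\mu(E_p)$. By Lemma \ref{pairwise} we may assume that
$\mu(E_p)\ge3\tau/4$, and that $|\langle f_p,f_q\rangle|\le(\gamma\tau)^2/32$
in $L^2(\mu)$ for $p\ne q$. Each of the primes in question satisfies
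$\langle1_D,f_p\rangle<-\gamma\tau/4$. If there are $b$ of them, then summing
over them and using the Cauchy--Schwarz inequality gives
$$\frac{b^2(\gamma\tau)^2}{16}\le\Big\|\sum_pf_p\Big\|_2^2
\le b+\frac{b^2(\gamma\tau)^2}{32}.$$
Hence $b\le32/(\gamma\tau)^2$.
\end{proof}

\section{Admissible families}\label{sec-adm}

\subsection{Return sets and lists}

\begin{de}
A {\em $(C,\eta)$-list in $[N]$} is a collection of at most $N^C$ subsets of
$[N]$, each with at least $\eta N$ elements. A {\em transversal} of the list
is a subset of $[N]$ which meets every member.
\end{de}

The order of the quantifiers in the next lemma matters: $C$ does not depend on
$L$.

\begin{lem}\label{lists}
Let $(X,\TT)$ be admissible and $\ep>0$. There is $C>0$ with the following
property. For each $L\in\N$ there is $\eta>0$ such that for all large $N$
there is a $(C,\eta)$-list $\O$ in $[N]$ for which each of the sets
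$$\{n\in[N]:\rho(T^{Ln}x,x)<\ep\},\qquad T\in\TT,\ x\in X,$$
contains a member of $\O$.
\end{lem}

\begin{proof}
Take $C_0$ from (A1) for $\ep/3$ and put $C=2C_0$. Given $L$, take $\eta$ and
$N_0$ from (A2) for $\ep/3$ and $L$. Let $N\ge\max(N_0,L,2)$. Apply (A1) with
$LN$ in place of $N$; there are at most $(LN)^{C_0}\le N^C$ classes. From each
nonempty class choose $(T_0,x_0)$, and put the set
$$D=\{n\in[N]:\rho(T_0^{Ln}x_0,x_0)<\ep/3\}$$
into $\O$. Then $|D|\ge\eta N$. If $(T,x)$ is in the same class and $n\in D$,
then
\[
\rho(T^{Ln}x,x)\le\rho(T^{Ln}x,T_0^{Ln}x_0)+\rho(T_0^{Ln}x_0,x_0)
+\rho(x_0,x)<\ep.\qedhere
\]
\end{proof}

\subsection{Minimal systems}

\begin{prop}
If $(X,T)$ is minimal and $(X,\{T\})$ satisfies {\rm(A1)}, then $(X,\{T\})$ is
admissible. This applies to every minimal subshift whose number of words of
length $n$ is bounded by a polynomial in $n$.
\end{prop}

\begin{proof}
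Given $L$, the space $X$ is a finite disjoint union of clopen sets which are
minimal under $T^L$. Cover each of them by finitely many nonempty open subsets
of diameter less than $\ep$. There is $R$ such that every $T^L$-orbit in one of
these minimal sets enters each member of its cover during any $R$ consecutive
steps. This gives (A2) with $\eta=1/(2R)$. For a subshift, an orbit segment of
length $N$ is determined up to $\ep$ by a word of length $N+O_\ep(1)$, which
gives (A1).
\end{proof}

\subsection{Nilsystems}

A single nilsystem is known to have polynomial complexity \cite{DDMSY}. We need
a bound which is uniform in the translation, although the translations do not
range over a compact set. The reduction in the first step below is standard;
compare \cite[Appendix C]{GTZ}.

\begin{prop}\label{nil-adm}
Let $G$ be a connected, simply connected nilpotent Lie group and $\Gamma$ a
discrete cocompact subgroup. The family of all translations $x\mapsto ax$,
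$a\in G$, of $X=G/\Gamma$ is admissible.
\end{prop}

\begin{proof}
{\em A compact set of parameters.} By (N2) there are compact sets
$K_i\subset G_i$ with $G_i=K_i(\Gamma\cap G_i)$. Put
$K=K_0\times\dots\times K_s$. We claim that for all $a\in G$ and $x\in X$ there
is $u\in K$ with
\begin{equation}\label{param}
a^nx=g_u(n)\Gamma\qquad(n\in\Z).
\end{equation}
Write $x=h\Gamma$. The sequence $a^nh=h(h^{-1}ah)^n$ has the form
\eqref{taylor}. By (N3), if we multiply a sequence $g_u$ on the right by
$\gamma^{\binom ni}$, with $\gamma\in\Gamma\cap G_i$, we get another sequence of
that form, and it has the same image in $X$. The values at $n=0,\dots,i-1$ are
unchanged, and the value at $n=i$ is multiplied by $\gamma$. So
$u_0,\dots,u_{i-1}$ are unchanged and $u_i$ becomes $u_i\gamma$. Doing this for
$i=0,1,\dots,s$ in turn, we move each $u_i$ into $K_i$. The claim follows.

\medskip

{\em Property {\rm(A1)}.} Use exponential coordinates for $u$, and a Euclidean
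norm on the Lie algebra. By (N2), $\log\big(g_u(n)g_v(n)^{-1}\big)$ is a
polynomial in $n,u,v$, and it vanishes when $u=v$. Hence there is $C_1$ such
that
$$\big|\log\big(g_u(n)g_v(n)^{-1}\big)\big|\le N^{C_1}|u-v|$$
for $u,v\in K$, $N\ge2$ and $0\le n\le N$. Since $X$ is compact, there is
$\beta>0$ such that $\rho(hy,y)<\ep$ for all $y\in X$ whenever
$|\log h|\le\beta$. For a suitable $C$ independent of $N$, we can split $K$
into at most $N^C$ sets of diameter at most $\beta N^{-C_1}$. Classify the
pairs $(a,x)$ by the set which contains a chosen parameter $u$ in
\eqref{param}. This gives (A1).

\medskip

{\em Property {\rm(A2)}.} By (N4) the open sets
$$\{u\in K:\rho(g_u(r)\Gamma,g_u(0)\Gamma)<\ep\},\qquad r\in\N,$$
cover $K$. So there is $R$ such that those with $r\le R$ cover $K$. By
\eqref{param}, for all $a\in G$ and $x\in X$ there is $r\in[R]$ with
$\rho(a^rx,x)<\ep$. Apply this to $a^{Lt}$ for each integer $1\le t\le N/R$.
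Each $t$ gives an $n=tr\in[N]$ with $\rho(a^{Ln}x,x)<\ep$, and each $n$ arises
from at most $R$ values of $t$. For $N\ge R$ we get at least $N/(2R^2)$
different $n$.
\end{proof}

\section{Two kinds of transversals}\label{sec-trans}

This section concerns arbitrary lists and involves no dynamics.

\subsection{Transversals whose small parts are $3$-colorable}

\begin{prop}\label{local}
Let $C>0$ and $0<\eta\le1$. There is $\kappa\in(0,1)$ such that the following
holds for all large $N$, with $m=\lceil(C+1)\eta^{-1}\log N\rceil$. For every
$(C,\eta)$-list in $[N]$ there are $w_1,\dots,w_m\in[N]$ such that
\begin{enumerate}
\item $\{w_1,\dots,w_m\}$ is a transversal of the list;
\item for each $\Lambda\subset[m]$ with $|\Lambda|\le\kappa m$ there is a map
$h_\Lambda:\Z\to\{0,1,2\}$ which is proper for $\{w_c:c\in\Lambda\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $w_1,\dots,w_m$ independently and uniformly in $[N]$. A given member of
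the list is missed with probability at most $e^{-\eta m}\le N^{-C-1}$. So (1)
fails with probability at most $1/N$.

Put $C_1=(C+2)/\eta$, so that $m\le C_1\log N$ for large $N$. Choose
$\kappa\in(0,1)$ with $C_1\kappa\log(5e/\kappa)\le1/10$, and put
$t=\lfloor\kappa m\rfloor$. Then
\begin{equation}\label{count}
\binom mt5^t\le\Big(\frac{5em}{t}\Big)^t\le
\Big(\frac{5e}{\kappa}\Big)^{\kappa m}\le N^{1/10}.
\end{equation}
It is enough to obtain (2) for the sets $\Lambda$ of size $t$.

Use the notation of Section \ref{sec-primes} with $J=[1/3,2/3]$. Fix $\Lambda$
of size $t$. For $p\in\PP_N$, let $H_p$ be the event that $w_c\in E_p$ for all
$c\in\Lambda$. If $H_p$ occurs, then
$$h_\Lambda(n)=\lfloor3\{n/p\}\rfloor$$
is proper for $\{w_c:c\in\Lambda\}$, where $\{\cdot\}$ is the fractional part.
Indeed, $h_\Lambda(n+w)=h_\Lambda(n)$ implies $\|w/p\|<1/3$.

By Lemma \ref{pairwise}, for large $N$ we have
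$\Pr(H_p)=\mu(E_p)^t\ge5^{-t}$, and for $p\ne q$,
$$\frac{\Pr(H_p\cap H_q)}{\Pr(H_p)\Pr(H_q)}
=\big(1+O(N^{-1/2})\big)^t=1+O(tN^{-1/2}).$$
Let $r=|\PP_N|$ and $Z=\sum_{p\in\PP_N}1_{H_p}/\Pr(H_p)$. Then $Z$ has mean $r$
and variance at most $5^tr+O(r^2tN^{-1/2})$. By Chebyshev's inequality,
$$\Pr(\text{no $H_p$ occurs})\le5^tN^{-1/5}+O(tN^{-1/2}).$$
Summing over $\Lambda$ and using \eqref{count}, we see that (2) fails with
probability $O(N^{-1/10})$. So for large $N$ some choice satisfies both (1) and
(2).
\end{proof}

\subsection{Almost bipartite transversals}

\begin{de}\label{almost}
Let $I$ be a nonempty finite set and $\delta>0$. A set $A\subset\N$ is
{\em $(I,\delta)$-bipartite} if there are maps $g_a:\Z\to\Z_2$ and sets
$B_a\subset\Z$, $a\in I$, such that
\begin{enumerate}
\item if $a\in I$, $n\in\Z$, $s\in A$ and $g_a(n+s)=g_a(n)$, then both $n$ and
$n+s$ belong to $B_a$;
\item each $n\in\Z$ belongs to $B_a$ for at most $\delta|I|$ indices $a$.
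\end{enumerate}
\end{de}

In the next statement it is essential that $I$ does not depend on $\eta$ or
$N$.

\begin{prop}\label{bip}
Let $C>0$ and $\delta>0$. There is a nonempty finite set $I$ such that for every
$\eta>0$ and all $N$ large in terms of $C,\delta,\eta$, every $(C,\eta)$-list in
$[N]$ has an $(I,\delta)$-bipartite transversal.
\end{prop}

\begin{proof}
{\em The set $I$.} Put $k=\lceil5C\rceil$ and $R=2k+7$. For $d\in\N$,
$a\in\{0,1,2,3\}^d$ and $\theta\in(\R/\Z)^d$, let
$$F_a(\theta)=\sum_{j=1}^d\cos2\pi(\theta_j+a_j/4).$$
If $\theta$ is fixed and $a$ is uniformly distributed, then the summands are
independent, are bounded by $1$, and have mean $0$ and variance $1/2$. By the
Berry--Esseen theorem, the proportion of $a$ with $|F_a(\theta)|\le R$ is
$O(R/\sqrt d)$, uniformly in $\theta$. Fix $d\ge4$ so large that this proportion
is at most $\delta$ for every $\theta$, and put $I=\{0,1,2,3\}^d$.

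\medskip

{\em The colorings.} Given primes $p_1,\dots,p_d$, not necessarily distinct,
put $\theta(n)=(n/p_1,\dots,n/p_d)$ and
$$A=\Big\{s\in[N]:\Big\|\frac s{p_j}-\frac12\Big\|\le\frac1d
\text{ for all but at most $k$ indices $j$}\Big\}.$$
Let $g_a(n)=1$ if $F_a(\theta(n))\ge0$ and $g_a(n)=0$ otherwise, and let
$$B_a=\{n\in\Z:|F_a(\theta(n))|\le R\}.$$
Condition (2) of Definition \ref{almost} holds by the choice of $d$. If
$s\in A$, then each exceptional index contributes at most $2$ to
$|F_a(\theta(n+s))+F_a(\theta(n))|$, and each other index at most $2\pi/d$. So
$$|F_a(\theta(n+s))+F_a(\theta(n))|\le2k+2\pi<R.$$
If $g_a(n+s)=g_a(n)$, the two terms do not have opposite signs, and both have
absolute value less than $R$. This is condition (1). Thus $A$ is
$(I,\delta)$-bipartite for every choice of the primes.

\medskip

{\em The choice of the primes.} Use the notation of Section \ref{sec-primes}
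with $J=[\frac12-\frac1d,\frac12+\frac1d]$ and $\tau=2/d$. Choose
$p_1,\dots,p_d$ independently and uniformly in $\PP_N$. Put
$\gamma_j=\eta(\tau/2)^j$.

Fix a member $D$ of the list. We define $D=D_0\supset D_1\supset\dots\supset
D_d$ with $\mu(D_j)\ge\gamma_j$. If $\mu(D_{j-1}\cap E_{p_j})\ge\gamma_j$, put
$D_j=D_{j-1}\cap E_{p_j}$. Otherwise call the index $j$ {\em lost} and put
$D_j=D_{j-1}$. If at most $k$ indices are lost, then $D_d$ is a nonempty subset
of $D\cap A$.

The set $D_{j-1}$ depends only on $p_1,\dots,p_{j-1}$. By Lemma \ref{few-bad}
with $\gamma=\gamma_{j-1}$, the conditional probability that $j$ is lost, given
these primes, is at most $MN^{-1/5}$, where $M=32/(\gamma_d\tau)^2$ does not
depend on $N$. So the probability that more than $k$ indices are lost is at
most $2^d(MN^{-1/5})^{k+1}$. Summing over the list, we find that $A$ fails to be
a transversal with probability at most
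$$2^dM^{k+1}N^{C-(k+1)/5}\le2^dM^{k+1}N^{-1/5}.$$
This is less than $1$ for large $N$.
\end{proof}

\section{Coloring the combination}\label{sec-link}

We now combine the two kinds of sets in the group $\Z\times\Z^m$. The number of
colors below depends on none of the parameters. Let $e_1,\dots,e_m$ be the
standard basis of $\Z^m$.

\begin{prop}\label{link}
Let $I$ be a nonempty finite set, $\delta>0$ and $m\ge2^{|I|+1}/\delta$. Let
$A_1,\dots,A_m\subset\N$ be $(I,\delta)$-bipartite. Let $w_1,\dots,w_m\in\N$, and
suppose that for each $\Lambda\subset[m]$ with $|\Lambda|\le2\delta m$ there is
$h_\Lambda:\Z\to\{0,1,2\}$ which is proper for $\{w_c:c\in\Lambda\}$. Then there
is a map $\varphi:\Z\times\Z^m\to\Z_{216}$ such that
$$\varphi(y+w_c,\,x+se_c)\ne\varphi(y,x)$$
for all $y\in\Z$, $x\in\Z^m$, $c\in[m]$ and $s\in A_c$.
\end{prop}

\begin{proof}
Let $g_{c,a}$ and $B_{c,a}$, $a\in I$, be as in Definition \ref{almost} for
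$A_c$, and fix one map $h_\Lambda$ for each $\Lambda$. For $x\in\Z^m$ and
$a\in I$, put
$$\Lambda_a(x)=\{c\in[m]:x_c\in B_{c,a}\}.$$
By Definition \ref{almost}(2) we have
$\sum_{a\in I}|\Lambda_a(x)|\le\delta|I|m$. Hence
\begin{equation}\label{average}
\text{for each $x$ there is $a\in I$ with $|\Lambda_a(x)|\le\delta m$.}
\end{equation}
The difficulty is to choose $a$ consistently at the two ends of an edge. We
make three choices, one of which will always be consistent.

\medskip

{\em Three partitions of $\Z^m$.} The {\em type} of the index $c$ at $x$ is the
set $\{a\in I:x_c\in B_{c,a}\}$. For $z\subset I$, let $\nu_z(x)$ be the number
of indices of type $z$ at $x$. Then
\begin{equation}\label{types}
|\Lambda_a(x)|=\sum_{z\ni a}\nu_z(x).
\end{equation}
For $i\in\{0,1,2\}$, say that $x$ and $x'$ lie in the same {\em $i$-cell} if
$$\Big\lfloor\frac{\nu_z(x)+i}3\Big\rfloor
=\Big\lfloor\frac{\nu_z(x')+i}3\Big\rfloor\qquad\text{for all }z\subset I.$$

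In each $i$-cell choose a point, and for that point choose $a$ as in
\eqref{average}. Write $a_i(x)$ for the element of $I$ chosen for the $i$-cell
containing $x$, and put $\Lambda^i(x)=\Lambda_{a_i(x)}(x)$. Within one cell each
$\nu_z$ varies by at most $2$. So \eqref{types} gives
\begin{equation}\label{small}
|\Lambda^i(x)|\le\delta m+2\cdot2^{|I|}\le2\delta m\qquad(x\in\Z^m).
\end{equation}

\medskip

{\em The coloring.} By \eqref{small} we may define
$$\varphi_i(y,x)=\Big(\sum_{c=1}^mg_{c,a_i(x)}(x_c),\ h_{\Lambda^i(x)}(y)\Big)
\in\Z_2\times\{0,1,2\}.$$
Put $\varphi=(\varphi_0,\varphi_1,\varphi_2)$, and identify the $6^3$ possible
values with $\Z_{216}$ in any way.

\medskip

{\em Verification.} Let $x'=x+se_c$ and $y'=y+w_c$, where $s\in A_c$. Only the
index $c$ can have different types at $x$ and $x'$. So at most two of the
numbers $\nu_z$ change, each by $1$. A change of $\nu$ by $1$ alters
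$\lfloor(\nu+i)/3\rfloor$ for exactly one $i\in\{0,1,2\}$. Hence there is $i$
such that $x$ and $x'$ lie in the same $i$-cell. Put $a=a_i(x)=a_i(x')$.

If $g_{c,a}(x_c+s)\ne g_{c,a}(x_c)$, then the first coordinates of
$\varphi_i(y',x')$ and $\varphi_i(y,x)$ differ, since all other summands agree.

Otherwise both $x_c$ and $x_c+s$ lie in $B_{c,a}$, by Definition
\ref{almost}(1). The other coordinates of $x$ and $x'$ agree, so
$\Lambda^i(x')=\Lambda^i(x)$. Call this set $\Lambda$; it contains $c$. Then
$h_\Lambda(y+w_c)\ne h_\Lambda(y)$, and the second coordinates differ.
\end{proof}

\section{Proofs of the main results}\label{sec-proof}

\subsection{Proof of Theorem \ref{main}}

List the pairs consisting of one of the given families and a number
$\ep\in\{1,\frac12,\frac13,\dots\}$ in a sequence indexed by
$\sigma=1,2,\dots$. Stage $\sigma$ of the construction treats the $\sigma$-th
pair.

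\subsubsection{The set $S$}

We define integers $0=J_0<J_1<\cdots$ and $N_j\ge1$ $(j\ge0)$, and we put
$$b_j=3(N_j+1),\qquad L_0=1,\qquad L_{j+1}=b_jL_j.$$
Stage $\sigma$ determines $J_\sigma$ and the $N_j$ with
$J_{\sigma-1}\le j<J_\sigma$.

Let $(X,\TT)$ and $\ep$ be the $\sigma$-th pair, and write $j=J_{\sigma-1}$. The
number $L_j$ is already known. Make the following choices in order.

\begin{enumerate}
\item[(a)] Take $C$ from Lemma \ref{lists} for $\ep/2$, and take $\eta$ from the
same lemma for $L=L_j$. Take $\kappa$ from Proposition \ref{local} for $C,\eta$,
and put $\delta=\kappa/2$. Take $I$ from Proposition \ref{bip} for $C,\delta$.

\item[(b)] Choose $N_j$ so large that Lemma \ref{lists} and Proposition
\ref{local} apply with $N=N_j$, and that the number $m$ in Proposition
\ref{local} is at least $2^{|I|+1}/\delta$. We obtain $w_1,\dots,w_m\in[N_j]$
which satisfy the hypothesis of Proposition \ref{link}, and such that
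\begin{equation}\label{R1}
\forall\,T\in\TT,\ x\in X\ \ \exists\,c\in[m]:\quad
\rho(T^{w_cL_j}x,x)<\ep/2.
\end{equation}

\item[(c)] For $c=1,\dots,m$ in turn, the number $L_{j+c}$ is now known. Apply
Lemma \ref{lists} with $L=L_{j+c}$. The density it gives may be smaller than
$\eta$, but the exponent is still $C$. So for a large enough $N_{j+c}$,
Proposition \ref{bip} gives an $(I,\delta)$-bipartite set $A_c\subset[N_{j+c}]$,
with the same $I$, such that
\begin{equation}\label{R2}
\forall\,T\in\TT,\ x\in X\ \ \exists\,s\in A_c:\quad
\rho(T^{sL_{j+c}}x,x)<\ep/2.
\end{equation}
\end{enumerate}

Put $J_\sigma=j+m+1$ and
$$S_\sigma=\{w_cL_j+sL_{j+c}:c\in[m],\ s\in A_c\},\qquad
S=\bigcup_{\sigma\ge1}S_\sigma.$$

Let $T\in\TT$ and $x\in X$. Choose $c$ by \eqref{R1}. Then apply \eqref{R2} to
the point $T^{w_cL_j}x$ to choose $s\in A_c$. The number
$n=w_cL_j+sL_{j+c}\in S_\sigma$ satisfies $\rho(T^nx,x)<\ep$. This proves
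statement (1).

\subsubsection{Avoiding carries}

Let $\Omega$ be the odometer defined by $(b_j)$. With the notation of stage
$\sigma$, let $\varphi$ be given by Proposition \ref{link}, and define
$\psi_\sigma,\Psi_\sigma:\Omega\to\Z_{216}$ by
$$\psi_\sigma(\omega)=\varphi\big(\omega_j,(\omega_{j+1},\dots,\omega_{j+m})\big),
\qquad\Psi_\sigma=\psi_1+\dots+\psi_\sigma.$$
Thus $\Psi_\sigma(\omega)$ depends only on $\omega$ modulo $L_{J_\sigma}$. Let
$\xi\in\Omega$ have the digits $b_l/3$. For $i\in\{0,1,2\}$ the element $i\xi$
has the digits $ib_l/3$.

\begin{lem}\label{carry}
Let $\omega\in\Omega$ and $n\in S_\sigma$. There is $i\in\{0,1,2\}$ such that no
carry occurs when $n$ is added to $\omega+i\xi$. For this $i$,
$$\Psi_\sigma(\omega+i\xi+n)\ne\Psi_\sigma(\omega+i\xi).$$
\end{lem}

\begin{proof}
Write $n=w_cL_j+sL_{j+c}$. Its only nonzero digits are $w_c\le N_j$ and
$s\le N_{j+c}$. Call $i$ {\em dangerous at $l$} if
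$(\omega+i\xi)_l\ge b_l-N_l$. Modulo $b_l$, this digit equals $\omega_l+ib_l/3$
or $\omega_l+ib_l/3+1$. So if $i$ is dangerous at $l$, then $\omega_l+ib_l/3$ is
congruent to one of
$$b_l-N_l-1,\ \dots,\ b_l-1.$$
These are $b_l/3$ consecutive residues, so at most one $i$ is dangerous at $l$.

Choose $i$ which is dangerous neither at $j$ nor at $j+c$. Adding $n$ to
$\omega+i\xi$ then increases digit $j$ by $w_c$ and digit $j+c$ by $s$, and
changes no other digit. So $\psi_\sigma$ changes, by Proposition \ref{link}, and
$\psi_1,\dots,\psi_{\sigma-1}$ do not.
\end{proof}

\subsubsection{The system $Y$}

For $\omega\in\Omega$, an {\em $(i,\sigma)$-block of $\omega$} is an interval of
integers $[t,t+L_{J_\sigma})$ with $\omega+i\xi+t\equiv0\pmod{L_{J_\sigma}}$. For
fixed $i$ and $\sigma$ these blocks partition $\Z$, and the partitions become
coarser as $\sigma$ grows.

Consider pairs $(\omega,u)$, where $\omega\in\Omega$ and $u=(u_0,u_1,u_2)$ with
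$u_i:\Z\to\Z_{216}$. They form a compact metrizable space, on which
$$T_Y(\omega,u)=(\omega+1,\,u(\,\cdot+1))$$
is a homeomorphism. Let $Y_\sigma$ be the set of pairs such that, for each
$i\in\{0,1,2\}$, the function
$$t\longmapsto u_i(t)-\Psi_\sigma(\omega+i\xi+t)$$
is constant on every $(i,\sigma)$-block of $\omega$.

The set $Y_\sigma$ is closed and invariant. It is nonempty, because we may take
$u_i(t)=\Psi_\sigma(\omega+i\xi+t)$. As $t$ runs through an $(i,\sigma)$-block,
the digits of $\omega+i\xi+t$ in positions $l\ge J_\sigma$ do not change, and so
neither does $\psi_{\sigma+1}(\omega+i\xi+t)$. Hence
$Y_{\sigma+1}\subset Y_\sigma$. By compactness, $\bigcap_\sigma Y_\sigma$ is
nonempty. Let $Y$ be a minimal subset of it.

\medskip

{\em Proof of {\rm(2)}.} Partition $Y$ according to the value of
$u(0)\in\Z_{216}^3$. There are at most $216^3=6^9$ cells, and they are clopen.
Let $(\omega,u)\in Y$ and $n\in S_\sigma$, and take $i$ from Lemma \ref{carry}.
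Since $n<L_{J_\sigma}$ and no carry occurs, $0$ and $n$ lie in the same
$(i,\sigma)$-block of $\omega$. Therefore
$$u_i(n)-u_i(0)=\Psi_\sigma(\omega+i\xi+n)-\Psi_\sigma(\omega+i\xi)\ne0.$$
So $(\omega,u)$ and $T_Y^n(\omega,u)$ lie in different cells.

\medskip

{\em Proof of {\rm(3)}.} The projection $Y\to\Omega$ is onto, because $\Omega$ is
minimal. Fix $\omega$ and $i$. Call two integers equivalent if they lie in a
common $(i,\sigma)$-block of $\omega$ for some $\sigma$. The lengths of the
blocks tend to infinity, so among any three integers two are equivalent. Thus
there are at most two classes. For $(\omega,u)\in Y$ and equivalent $t,t'$, the
difference $u_i(t)-u_i(t')$ is determined by $\omega$. So there are at most
$216^2$ possibilities for $u_i$, and at most $216^6=6^{18}$ for $u$.

This completes the proof of Theorem \ref{main}.\qed

\subsection{Nil$_d$ Bohr$_0$-sets and almost automorphy}

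\begin{proof}[Proof of Theorem \ref{main-nil}]
By (N2) there are countably many pairs $(G,\Gamma)$ with $G$ connected and
simply connected. By Proposition \ref{nil-adm} each gives an admissible family.
Apply Theorem \ref{main} to these families.

By (N1) and statement (1), the set $S$ meets $N(x,V)$ for every point $x$ of
every nilsystem and every neighborhood $V$ of $x$. So $S\in\F_{d,0}^*$ for all
$d$. Let $U$ be a nonempty cell in statement (2). Then $N(U,U)\cap S=\emptyset$,
so $S\notin\F_{Bir}$.

Take $y\in U$ and put $A=N(y,U)$. This set is syndetic, since $Y$ is minimal, and
$A-A\subset N(U,U)$. Thus $A-A$ is disjoint from $S$, and cannot be a Nil$_d$
Bohr$_0$-set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-families}]
The set $S$ of Theorem \ref{main-nil} lies in $\F_{e,0}^*$ for all
$e\in\N\cup\{\infty\}$. So it is enough to note that each family in \eqref{six}
is contained in $\F_{Bir}$. The inclusions
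$$\F_{Poi_d}\subset\F_{Bir_d}\subset\F_{Bir},\qquad
\F_{P_d}\subset\F_{B_d}\subset\F_{Bir},\qquad\F_{SG_d}\subset\F_{fSG_d}$$
follow from the definitions, and $\F_{fSG_d}\subset\F_{P_d}$ is
\cite[Proposition 5.10]{HSY11}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-AA}]
Take $S$ and $Y$ from the proof of Theorem \ref{main-nil}. Statement (2) is part
of Theorem \ref{main}. For (1), by \cite[Theorem 6.8]{HSY11} the set $N(x,V)$
belongs to $\F_{e,0}$ for some finite $e$. A power of a nilrotation is a
nilrotation, so $\{n:rn\in N(x,V)\}\in\F_{e,0}$ for each $r\in[\ell]$. Since
$\F_{e,0}$ is a filter, the intersection of these $\ell$ sets is in $\F_{e,0}$,
and so it meets $S$.
\end{proof}

\subsection{Some further questions}

(1) The step from \eqref{R1} to \eqref{R2} uses only returns of a point to its
own neighborhood. Our theorem says nothing about the sets $N(x,V)$ with
$x\notin V$. Is there a syndetic set whose difference set contains no nonempty
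set $N(x,V)$, with $V$ open, coming from a minimal nilsystem?

\medskip

(2) Polynomial growth in (A1) is used in both Propositions \ref{local} and
\ref{bip}. Does Theorem \ref{main} remain true if the bound $N^C$ is replaced by
$N^{C\log N}$?

\end{document}
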